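\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Gm}{\mathbb G_{\rm m}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\hh}{\widehat h}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dft}{def}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

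\title[Effective bounds for atypical intersections]{Effective bounds for atypical intersections in algebraic tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every atypical subvariety of a subvariety $W$ of $\Gm^N$ satisfies a binomial equation $x^b=\gamma$ in which $b$, and the degree and height of $\gamma$, are bounded polynomially in terms of $W$. The exponent is effective and depends only on $N$. This is the effective Zilber conjecture with cosets in place of torsion cosets. It gives the conjecture itself for all surfaces not contained in a coset.

We deduce that the number and the degrees of the maximal atypical subvarieties of any complex subvariety are bounded by a computable function of $N$ and of its degree. Consequently, the solution set of any sparse system is a union of complete intersections outside hypersurfaces whose number and sparsity are effectively bounded in terms of the number of monomials alone.
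\end{abstract}

\maketitle

\section{Introduction}

The \emph{rank} of an irreducible subvariety $Y\subset\Gm^N$ is the dimension of the smallest algebraic subgroup $\langle Y\rangle$ containing it, and its \emph{defect} is $\dft(Y)=\rank(Y)-\dim(Y)$. If $Y$ lies in an irreducible subvariety $W$, it is \emph{atypical} in $W$ when
\[
\dft(Y)<\codim(W).
\]
These subvarieties govern the overdetermined sparse systems. Indeed, the solutions in $\Gm^n$ of
\begin{equation}\label{eq:system}
\sum_{j=1}^N\alpha_{i,j}x^{a_j}=0,\qquad i=1,\dots,s,
\end{equation}
form the preimage of a linear subvariety $W\subset\Gm^N$ under the homomorphism $\varphi(x)=(x^{a_1},\dots,x^{a_N})$. Each component of codimension smaller than $\codim(W)$ is mapped into an atypical subvariety.

Zilber conjectured that finitely many torsion cosets of codimension~1 contain all the atypical subvarieties of $W$ \cite{Zil}. Amoroso, Leroux and Sombra stated the \emph{effective Zilber conjecture}, which adds that these torsion cosets can be computed from $W$. Assuming it, they reduced \eqref{eq:system} to well-determined systems in time quasi-linear in the logarithm of the degree \cite{ALS}.

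For a long time Zilber's conjecture was known only in special cases, such as curves \cite{Mau} and subvarieties of codimension~2 \cite{BMZ}. The case of curves is effective \cite{BHMZ,Hab12}. Habegger's bounded height theorem \cite{Hab09}, made explicit in \cite{Hab12}, applies in every dimension, but only outside the anomalous locus. That locus is all of $W$ as soon as $W$ is, for instance, a product of two curves in tori of dimension at least~2.

In September 2026, OpenAI gave a proof of the analogous conjecture for abelian varieties, noting that it provides no effective or uniform bound \cite{OAI}. Dill and Ottolini report that OpenAI has since released a proof for mixed Shimura varieties, which covers tori, and that Alp\"oge has announced an effective proof without publishing it \cite[\S1]{DO}. We have seen neither of these two works. We therefore claim no novelty for qualitative finiteness, although it is reproved here. Our subject is the bounds.

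\begin{theorem}\label{thm:A}
For each $N$ there is an effectively computable $c=c(N)$ with the following property. Let $W\subset\Gm^N$ be an irreducible subvariety defined over a number field $K$, and let $\Delta\ge2$ bound $[K:\Q]$ and the degree and height of $W$. Then every atypical subvariety of $W$ satisfies an equation $x^b=\gamma$ with $b\in\Z^N\setminus\{0\}$, $\gamma\in\Qb^\times$ and
\begin{equation}\label{eq:bounds}
|b|\le\Delta^c,\qquad[\Q(\gamma):\Q]\le\Delta^c,\qquad h(\gamma)\le\Delta^c.
\end{equation}
\end{theorem}

This follows from Theorem~\ref{thm:main}, which also covers the points of $W$ that lie within height $\Delta^{-c}$ of an algebraic subgroup of codimension greater than $\dim(W)$.

There are finitely many pairs $(b,\gamma)$ satisfying \eqref{eq:bounds}, and they can be listed. Call $W$ \emph{transverse} if it lies in no translate of a proper subtorus. For such a $W$, of any dimension, we can thus compute a proper closed subset containing all the atypical subvarieties. In dimension two this settles the conjecture of \cite{ALS}.

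\begin{corollary}\label{cor:surfaces}
The effective Zilber conjecture holds for every transverse surface in $\Gm^N$ defined over $\Qb$.
\end{corollary}

When $W$ is not transverse, Theorem~\ref{thm:A} gives no direct information. We apply it instead to a fibered power of the family of all subvarieties of a given degree. This removes both the transversality and the dependence on the coefficients.

\begin{theorem}\label{thm:B}
There is a computable function $C(N,\delta)$ such that every irreducible complex subvariety $W\subset\Gm^N$ of degree at most $\delta$ has at most $C(N,\delta)$ maximal atypical subvarieties, each of degree at most $C(N,\delta)$. In particular, Zilber's conjecture holds for $W$ with at most $C(N,\delta)$ torsion cosets.
\end{theorem}

This extends to all atypical intersections the effective uniformity known for groups of finite rank \cite{ESS,Rem02,AV}, though with much weaker constants. For sparse systems it gives the following.

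\begin{theorem}\label{thm:C}
There is a computable function $C(N)$ with the following property. To each complex matrix $(\alpha_{i,j})$ with $N$ columns one can attach a list of at most $C(N)$ tuples $(T,F_1,\dots,F_e,G)$, where $T\subset\Gm^N$ is a torsion coset and $F_1,\dots,F_e,G$ are Laurent polynomials with at most $C(N)$ terms. For every $n$ and all exponents $a_j\in\Z^n$, the solution set of \eqref{eq:system} in $\Gm^n$ is the union of the sets
\[
\bigl(\varphi^{-1}(T)\cap V(F_1\circ\varphi,\dots,F_e\circ\varphi)\bigr)\setminus V(G\circ\varphi),
\]
and each of them is empty or of pure codimension $e$ in $\varphi^{-1}(T)$.
\end{theorem}

The set $\varphi^{-1}(T)$ is empty or a complete intersection of binomials, computable in quasi-linear time \cite[\S2.3]{ALS}. So this is a decomposition of the kind obtained conditionally in \cite{ALS}, with bounds that are effective and independent of the coefficients and of their field.

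We do not prove the effective Zilber conjecture in full. For a general $W$ we bound the number of torsion cosets but cannot find them, and the same goes for the list in Theorem~\ref{thm:C}. Finding them would solve unit equations in three or more unknowns, see Example~\ref{ex:unit}.

\bigskip

The general plan of the proof is the one used for abelian varieties in \cite{OAI}. The coordinates of a point are sorted into blocks by the magnitude of their heights, and each block receives a copy of the lower ones. A product form of Ax's theorem then reduces the problem to a nondegenerate situation. The large blocks are treated by the method of Vojta and Faltings. The bounded block is treated by combining a positivity of Bogomolov type with the product theorem over $\Q$.

In \cite{OAI} this is done for an infinite sequence of points, by compactness and equidistribution. We work with a single point, and this needs three other arguments. The blocks come from a finite refinement process (Lemma~\ref{lem:scales}). The reduction is made quantitative by tropical geometry and the {\L}ojasiewicz inequality (Lemma~\ref{lem:reduce}), extending an idea of Habegger for one block \cite{Hab12}. The positivity is obtained by degenerating the large blocks to cosets, which can only lower a Mahler measure, and then applying the almost optimal Bogomolov bound (Proposition~\ref{prop:positive}).

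Two questions are left open by this method.

\begin{problem}
Bound effectively the heights of the maximal atypical subvarieties of a subvariety defined over $\Qb$.
\end{problem}

\begin{problem}
Decide whether $C(N,\delta)$ in Theorem~\ref{thm:B} can be taken polynomial in $\delta$ for fixed $N$.
\end{problem}

\section{Notation and auxiliary results}

The letter $c$ denotes effectively computable positive constants that depend only on the dimension of the ambient torus. They may change from line to line. The parameter $B$ is always at least~2, so numerical factors are absorbed in $B^c$. The exponents $C',C_0,C_1,\dots$ are effectively computable from the dimension and from the exponents chosen before them. We write $|\cdot|$ for the Euclidean norm.

\subsection{Points and polynomials}

The symbol $\sum_v$ denotes the sum over the places of a number field containing the data, with the usual weights $[K_v:\Q_v]/[K:\Q]$. Let $h$ be the absolute logarithmic Weil height. For $x\in\Gm^n(\Qb)$ and $\lambda\in\R^n$ we set
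\[
h(x)=\sum_ih(x_i),\qquad h(x^\lambda)=\frac12\sum_v\Bigl|\sum_i\lambda_i\log|x_i|_v\Bigr|.
\]
The second expression is a seminorm in $\lambda$, bounded by $|\lambda|h(x)$. For integral $\lambda$ it is the height of the number $x^\lambda$.

For a Laurent polynomial $f$, let $\|f\|_v$ be the sum of the absolute values of its coefficients if $v$ is infinite, and their maximum if $v$ is finite. Put $h(f)=\sum_v\log\|f\|_v$, and define $m(f)$ likewise, using the Mahler measure at the infinite places. The function $m$ is additive and nonnegative. It does not increase when $f$ is restricted to a face of its Newton polytope. For a polynomial,
\begin{equation}\label{eq:mahler}
m(f)\le h(f)\le m(f)+\sum_i\deg_{x_i}(f).
\end{equation}

\subsection{Subvarieties}

Let $X\subset\Gm^n$ be irreducible of dimension $d$. We identify a tuple $\psi$ of vectors of $\Z^n$ with the corresponding monomial map. For $d$ vectors, let $\deg_X(\psi)$ be the degree of $\psi\colon X\to\Gm^d$, taken to be $0$ if this map is not dominant. For $d+1$ vectors, the cycle $\psi_*X$ is the divisor of a Laurent polynomial $\Phi$, and we set $m_X(\psi)=m(\Phi)$ when $X$ is defined over $\Qb$. Both functions are homogeneous of degree one in each vector, so they extend to rational vectors.

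We define $\deg(X)$ and $\hh(X)$ as the sums of $\deg_X$ and of $m_X$ over all sets of $d$, respectively $d+1$, standard basis vectors. Up to the factors $d!$ and $(d+1)!$, these are the degree and the normalized height in $(\mathbb P^1)^n$, see \cite{DP}. Any other usual choice leads to the same Theorem~\ref{thm:A}. Let $\mu(X)$ be the essential minimum of $h$ on $X$. Zhang's inequalities \cite{Zha} read
\begin{equation}\label{eq:zhang}
\frac{\hh(X)}{\deg(X)}\le\mu(X)\le(d+1)\frac{\hh(X)}{\deg(X)}.
\end{equation}

We extend $\deg$ and $\hh$ additively to cycles, and so to varieties irreducible over $\Q$. A variety or a polynomial has \emph{size} $(B,H)$ if its degree is at most $B$ and its height is at most $H$. The next lemma is a standard consequence of \eqref{eq:mahler}, \eqref{eq:zhang} and the geometric and arithmetic B\'ezout theorems \cite{BGS}.

\begin{lemma}\label{lem:size}
Let $k$ be $\Q$ or $\Qb$, and let $X$ be $k$-irreducible of size $(B,H)$ with $H\ge1$. The following have size $(B^c,B^cH)$:
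\begin{enumerate}
\item the closure of the image of $X$ under a homomorphism with entries bounded by $B$;
\item the $k$-irreducible components of the subset of $X$ cut out by polynomials over $k$ of size $(B,H)$;
\item the equation of $X$, if $X$ is a hypersurface.
\end{enumerate}
\end{lemma}

\subsection{Degenerations}

We use \cite{MS} as a reference for tropical geometry. The tropical variety of an irreducible complex subvariety $X$ is a rational fan of pure dimension $d$. A maximal cone determines a subtorus $T_\tau$ of dimension $d$, and the exterior product $\tau\in\bigwedge^d\Z^n$ of a basis of its cocharacters. Let $\cT(X)$ be the set of these $\tau$.

The \emph{initial degenerations} of $X$ are its limits under translation by one-parameter subgroups. For each $\tau$, one of them is supported on a nonempty finite union of cosets of $T_\tau$. For a product of varieties, the elements of $\cT$ are the exterior products of those of the factors.

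We regard $\lambda\in\CC^n$ as the form $\sum_i\lambda_i\,dx_i/x_i$. We write $\iota_\tau$ for contraction with $\tau$.

\begin{lemma}\label{lem:trop}
\begin{enumerate}
\item If $X'$ is a component of an initial degeneration of $X$, then $\deg_{X'}\le\deg_X$. If $X$ is defined over $\Qb$, then also $m_{X'}\le m_X$. In particular, for $\tau\in\cT(X)$,
\[
|\langle\psi_1\wedge\dots\wedge\psi_d,\tau\rangle|\le\deg_X(\psi),\qquad|\tau|\le\deg(X).
\]
\item A form $\omega\in\bigwedge^d\CC^n$ vanishes on $X$ if and only if $\langle\omega,\tau\rangle=0$ for all $\tau\in\cT(X)$.
\item The space of forms $\lambda\in\CC^n$ vanishing on $X$ has a basis of vectors $b\in\Z^n$ with $|b|\le(2\deg X)^c$ and $x^b$ constant on $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\psi$ consist of $l$ vectors. Over the family of translates of $X$, take the closure of the graph of $\psi$ in $\mathbb P^n\times\Gm^l\times\mathbb A^1$. Its fiber over $0$ is an effective cycle containing the graph over $X'$. Proper push-forward commutes with specialization \cite[\S10.1]{Ful}. Hence the limit of the translates of $\psi_*X$ is at least $\psi_*X'$. For $l=d$ this is the first inequality. For $l=d+1$ it says that the equation of $\psi_*X'$ divides a face polynomial of the equation of $\psi_*X$, which gives the second.

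(2) Compactify a resolution of $X$ by a simple normal crossings divisor. At a point where $d$ boundary components meet, the iterated residue of $\omega$ is $\langle\omega,w_1\wedge\dots\wedge w_d\rangle$, where $w_i$ lists the orders of the coordinates along the $i$-th component. The cones spanned by such vectors along the boundary strata have the tropical variety as their union. So the nonzero products $w_1\wedge\dots\wedge w_d$ are, up to scalars, the elements of $\cT(X)$. This proves one implication.

For the other we may take $\omega$ rational. Its cohomology class then lies in $F^d\cap\overline{F^d}$. If all the iterated residues vanish, the class has weight less than $2d$, so it is zero. A logarithmic form with zero class is zero \cite[\S3.2]{Del}.

(3) If $\lambda$ vanishes on $X$, so does every $d$-form $\lambda\wedge\omega'$. By (2), $\lambda$ then vanishes on each $T_\tau$. These are linear conditions with integer coefficients bounded by $\deg(X)$. Conversely, an integral solution $b$ vanishes on the tropical variety, so $x^b$ is constant on $X$.
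\end{proof}

\subsection{Three tools}

The first tool is Faltings' product theorem \cite{Fal}, in the explicit form due to Evertse \cite{Eve}.

\begin{theorem}\label{thm:product}
Let $k$ be $\Q$ or $\Qb$, and let $F\in k[u_1,\dots,u_l]$ be nonzero, of degree at most $D_j$ in the group of variables $u_j$. Let $S\ge2$ and suppose that $D_j/D_{j+1}\ge S^c$ for all $j$. Suppose that, at an algebraic point $a$, every monomial in the Taylor expansion of $F$ has degrees $i_1,\dots,i_l$ with $\sum_ji_j/D_j\ge1/S$. Then for some $j$ there is a nonzero polynomial in $k[u_j]$ that vanishes at $a_j$ and has size
\[
\bigl(S^c,\ S^c(D_1+h(F))/D_j\bigr).
\]
\end{theorem}

Evertse's corollary gives a proper subvariety through $a_j$. It bounds its degree, its height, and the degree of its field of definition over that of $F$. Our polynomial is the equation of a coordinate projection of the union of its conjugates over $k$. The case $l=1$ follows from the case $l=2$: take a power of $F$ and add a dummy variable, evaluated at a point of very large height.

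The second tool is the Bogomolov bound of Amoroso and David \cite{AD}, made explicit by Amoroso and Viada \cite{AV}. They bound $\mu(Y)$ below by the inverse of the obstruction index, up to a power of its logarithm. That index is at most $c\deg(Y)^{1/\codim(Y)}$.

\begin{theorem}\label{thm:bogomolov}
If $Y\subset\Gm^n$ is transverse, defined over $\Qb$ and of codimension $e\ge1$, then $\mu(Y)\ge2^{-c}\deg(Y)^{-1/e-1/(2n^2)}$.
\end{theorem}

The third is an effective {\L}ojasiewicz inequality, as in \cite{Sol}.

\begin{lemma}\label{lem:loj}
Let $g$ be a nonnegative polynomial function on the set of orthonormal $l$-tuples in $\R^n$, of degree at most $2n$ and with integer coefficients bounded by $B$. Let $0<\rho\le1$. Then every tuple where $g\le(\rho/B)^c$ is within distance $\rho$ of a tuple where $g=0$.
\end{lemma}

\begin{proof}
Let $\eta(\rho)$ be the minimum of $g$ over the tuples at distance at least $\rho$ from its zeros, when there are such tuples. It is positive and nondecreasing. By quantifier elimination \cite[Theorem 14.16]{BPR}, we have $p(\rho,\eta(\rho))=0$ for a nonzero integral polynomial $p$ of degree at most $c$ and coefficients at most $B^c$. We may assume that $p(\rho,0)$ is not identically zero. For $\rho\le B^{-c}$ we get $|p(\rho,0)|\ge\rho^c/2$, so $\eta(\rho)\ge(\rho/B)^c$. Monotonicity extends this to all $\rho\le1$.
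\end{proof}

\section{Height inequalities on a product}

\begin{definition}
A \emph{scaled point} of \emph{level} $B$ and \emph{gap} $\Lambda\ge1$ is an algebraic point $Q=(Q_0,\dots,Q_r)$ of $\Gm^n=\prod_j\Gm^{n_j}$, together with integers $H_0=1,H_1,\dots,H_r$. We require that $H_{j+1}\ge\Lambda H_j$ and that every coordinate of $Q_j$ has height at most $BH_j$. Blocks with $n_j=0$ are allowed.

For $\lambda\in\R^n$, let $\lambda^\flat$ be obtained by dividing the $j$-th block of $\lambda$ by $H_j$, and put
\[
q(\lambda)=h(Q^{\lambda^\flat})\le B^c|\lambda|.
\]
A subspace $R\subset\R^n$ is an \emph{$\varepsilon$-relation space} if $q(\lambda)\le\varepsilon|\lambda|$ on $R$.
\end{definition}

\begin{definition}
Let $k$ be $\Q$ or $\Qb$. Let $\theta\le B$ satisfy $\theta H_j\ge1$ whenever $n_j>0$. A \emph{$(k,B,\theta)$-support} of $Q$ is a product $X=\prod_jX_j$, where $X_j\subset\Gm^{n_j}$ is $k$-irreducible, contains $Q_j$ and has size $(B,\theta H_j)$.

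A \emph{cut of size $S$} is a polynomial over $k$ in the variables of one block $j$, of size $(S,S\theta H_j)$, that vanishes at $Q_j$ but not on $X_j$.
\end{definition}

By Lemma~\ref{lem:size}, a cut of size $S\ge B$ produces a $(k,S^c,S^c\theta)$-support of smaller dimension inside $X$.

In this section $Q$ has level $B$ and $X$ is a $(k,B,\theta)$-support. Choose geometric components $X_j^\circ$ of $X_j$ through $Q_j$, and put
\[
X^\circ=\prod_jX_j^\circ,\qquad d_j=\dim(X_j),\qquad d=\sum_jd_j,\qquad\Pi=\prod_jH_j^{-d_j}.
\]
Let $\lambda_1,\dots,\lambda_d$ be rational vectors of norm at most $B$, and let $\tau\in\cT(X^\circ)$. Lemma~\ref{lem:trop}(1) and the multihomogeneous B\'ezout theorem give
\begin{equation}\label{eq:deg}
|\langle\lambda_1\wedge\dots\wedge\lambda_d,\tau\rangle|\,\Pi\le\deg_{X^\circ}(\lambda_1^\flat,\dots,\lambda_d^\flat)\le B^c\,\Pi.
\end{equation}

A Laurent polynomial $s$ has \emph{weight} at most $L$ if the $j$-th block of each of its exponents has norm at most $L/H_j$. We write $\|s\|_{v,Q}$ for the $v$-norm of $x\mapsto s(Qx)$. The next lemma supplies a nonzero substitute for the value $s(Q)$. It is the usual index argument of \cite{Fal,Rem05}.

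\begin{lemma}\label{lem:value}
There is an effective constant $c_1$ with the following property. Let $S\ge B$, and suppose that $Q$ has gap $S^{c_1}$ and that there is no cut of size $S^{c_1}$. Let $L\ge H_r$. Let $s$ be a Laurent polynomial over $k$, not vanishing on $X^\circ$, of weight at most $L$ and with $h(s)\le S\theta L$. Then there are $\alpha\in\Qb^\times$ and numbers $\epsilon_v\ge0$ with $\sum_v\epsilon_v\le L/S$ such that
\[
|\alpha|_v\le e^{\epsilon_v}\|s'\|_{v,Q}
\]
for every $v$ and every Laurent polynomial $s'$ over $\CC_v$, of weight at most $L$, that agrees with $s$ on $X^\circ$.
\end{lemma}

We call the support \emph{$S$-generic} when the conditions on the gap and on the cuts hold.

\begin{proof}
Among the coordinates of block $j$, choose a transcendence basis $u_j$ for $X_j$. Every other coordinate $y$ of this block satisfies on $X_j$ an irreducible equation $f_y(u_j,y)=0$ over $k$, of size $(B^c,B^c\theta H_j)$. We normalize $f_y$ to have a coefficient equal to~1. Let $g_j\in k[u_j]$ be the product of the variables in $u_j$ and of the leading and constant coefficients of the $f_y$ with respect to $y$.

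Neither $g_j$ nor $\partial f_y/\partial y$ vanishes on $X_j$. As there is no cut, they do not vanish at $Q_j$. So $X^\circ$ is parametrized near $Q$ by
\[
u=u(Q)(1+U),\qquad y=y(Q)(1+V_y(U_j)),
\]
with power series $V_y$ without constant term. Write $s=\sum_i\alpha_iU^i$, and let $i_j$ be the degree of $U^i$ in block $j$. Put $S'=S^c$, with $c$ large enough for the estimate below.

\emph{Suppose that $\alpha_i\ne0$ for some $i$ with $\sum_jH_ji_j\le L/S'$.} The equation $f_y=0$ can be written $V=p_y(U_j,V)$, where $p_y$ has no constant term and no term equal to a constant times $V$. Let $A_{j,v}$ be the maximum of $1$ and of the $\|p_y\|_v$ for $y$ in block $j$. Then $\sum_v\log A_{j,v}\le B^cH_j$.

Let $v$ be finite and $|a|_v=A_{j,v}$. Iterating the equation shows that $aV_y(a^{-2}U_j)$ has $v$-integral coefficients. Hence
\[
|\alpha_i|_v\le\|s'\|_{v,Q}\prod_jA_{j,v}^{2i_j}.
\]
Let $v$ be infinite and $\rho=1/(S'A_{j,v})$. We have $|p_y|<\rho$ when $|V|=\rho$ and $U_j$ lies in the polydisc of radius $\rho^2$. By Rouch\'e's theorem, $V_y$ is holomorphic and bounded by $1/S'$ on this polydisc. Cauchy's inequality gives the same bound as before, with the extra factor $\exp(2nL/S')\prod_jS'^{\,2i_j}$. So we can take $\alpha=\alpha_i$, with
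\[
\sum_v\epsilon_v\le(B^c+2n+2\log S')L/S'\le L/S.
\]

\emph{Suppose that there is no such $i$.} Let $\mathcal K$ be the field generated over $k$ by the coordinates on $X^\circ$. It has degree at most $B^c$ over $k(u)$. For each coordinate $y$ of block $j$, the elements $g_jy^{\pm1}$ are integral over $k[u_j]$. Hence
\[
s^\sharp=s\prod_jg_j^{\lceil nL/H_j\rceil}
\]
is integral over $k[u]$. Its norm $F$ from $\mathcal K$ to $k(u)$ is a nonzero polynomial.

The conjugates of $g_jy^{\pm1}$ depend only on $u_j$, and grow at most like its $B^c$-th power. So the degree of $F$ in $u_j$ is at most $D_j=\lceil B^cL/H_j\rceil$. These conjugates are bounded by $\prod_y\|f_y\|_v^2$, the product being over block $j$. This holds for the Gauss norm if $v$ is finite, and on the unit torus if $v$ is infinite. So $h(F)\le B^cS\theta L$. Also $D_j\le B^c\theta L$ for every nonempty block.

The element $F/s^\sharp$ of $\mathcal K$ is integral over $k[u]$, so it is a power series in $U$. Every monomial of $F$ at $u(Q)$ therefore satisfies $\sum_jH_ji_j>L/S'$, and thus $\sum_ji_j/D_j\ge S^{-c}$. In particular $d>0$. Theorem~\ref{thm:product}, applied to the blocks with $d_j>0$, gives a cut of size $S^c$. This is excluded when $c_1$ is large.
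\end{proof}

We draw two inequalities from this lemma. The first is a version of Vojta's inequality. The auxiliary polynomial comes from Siegel's lemma, as in \cite{Hab12}.

\begin{proposition}\label{prop:vojta}
Let $k=\Qb$, and let $X$ be $S$-generic with $S\ge B^c$. Let $\lambda_1,\dots,\lambda_d$ be rational vectors of norm at most $B$, with $|\langle\lambda_1\wedge\dots\wedge\lambda_d,\tau\rangle|\ge1/B$ for some $\tau\in\cT(X)$. Then for all $j$,
\[
h(Q_j)\le B^c\Bigl(\sum_iq(\lambda_i)+\theta+\frac1S\Bigr)H_j.
\]
\end{proposition}

\begin{proof}
If $d=0$ then $h(Q_j)=\hh(X_j)\le\theta H_j$. Assume $d\ge1$, and let $\lambda_0$ be a standard basis vector. It suffices to bound $q(\lambda_0)$.

Choose a positive integer $M$ such that the vectors $\psi_i=M\lambda_i^\flat$, $0\le i\le d$, are integral. Then $\theta M\ge1$. Let $\Phi(z_0,\dots,z_d)$ be the irreducible equation of the hypersurface $\overline{\psi(X)}$. Let $p$ be its degree in $z_0$, and $D$ the sum of its partial degrees. By \eqref{eq:deg}, $D\le B^cp$. By \eqref{eq:zhang}, $\mu(X_j)\le c\theta H_j$, so this hypersurface has essential minimum at most $B^c\theta M$. Now \eqref{eq:zhang} and \eqref{eq:mahler} give $h(\Phi)\le B^c\theta MD$.

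Let $K$ be a large integer and $\ell=\lfloor Kp/(2dD)\rfloor$. We look for a polynomial $u\ne0$, of degree less than $\ell$ in $z_0$ and less than $K-D$ in each other variable, such that
\[
\Phi u=z_0^\ell s-t,\qquad\deg_{z_0}(s)<p,\quad\deg_{z_0}(t)<p.
\]
This is a system of at most $(\ell-p)K^d$ linear equations, each of height at most $h(\Phi)$, in $\ell(K-D)^d\ge(\ell-p/2)K^d$ unknowns. The Bombieri--Vaaler form of Siegel's lemma \cite[\S2.9]{BG} gives a solution with
\[
h(\Phi u)\le2\ell\,h(\Phi)/p+O(\log K)\le B^c\theta MK.
\]

We have $s\ne0$, since $\Phi u$ has degree at least $p$ in $z_0$. For the same reason of degree, $\Phi$ does not divide $s$. Substitute $z=\psi(x)$. Then $s$ and $z_0^{-\ell}t$ agree on $X$, do not vanish on it, and have weight at most $L=cBMK$. Apply Lemma~\ref{lem:value}, using $s$ at the places where $|z_0(Q)|_v\le1$ and $z_0^{-\ell}t$ at the others:
\[
|\alpha|_v\le e^{\epsilon_v}\|\Phi u\|_v\max(1,|z_0(Q)|_v)^{p-\ell}\prod_{i=1}^d\max(1,|z_i(Q)|_v)^K.
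\]
The product formula yields
\[
(\ell-p)Mq(\lambda_0)\le KM\sum_{i\ge1}q(\lambda_i)+B^c\theta MK+L/S.
\]
Divide by $KM$ and let $K\to\infty$.
\end{proof}

The second inequality says that the image of a generic point cannot be much smaller than the image of its support.

\begin{proposition}\label{prop:small}
Let $k=\Q$, and let $X$ be $S$-generic with $S\ge B$. For rational vectors $\lambda_0,\dots,\lambda_d$ of norm at most $B$,
\[
m_{X^\circ}(\lambda_0^\flat,\dots,\lambda_d^\flat)\le B^c\Bigl(\sum_iq(\lambda_i)+\frac1S\Bigr)\Pi.
\]
\end{proposition}

\begin{proof}
Let $\psi_i=M\lambda_i^\flat$ be integral. We may assume that $\overline{\psi(X^\circ)}$ is a hypersurface. Let $\Phi\in\Z[z_0,\dots,z_d]$ be the primitive irreducible equation of the union of its conjugates. Let $D_i$ be its partial degrees and $D=\sum_iD_i$. The ratio of height to degree is unchanged by taking multiples or conjugates of a cycle. So \eqref{eq:deg} gives
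\begin{equation}\label{eq:ratio}
m(\Phi)/D\ge B^{-c}M\,m_{X^\circ}(\lambda_0^\flat,\dots,\lambda_d^\flat)/\Pi.
\end{equation}

For large $K$, consider the integral polynomials with all partial degrees less than $K$, with the Euclidean norm on the coefficients. The multiples of $\Phi$ form a saturated sublattice of rank $\prod_i(K-D_i)$, with basis the $z^\nu\Phi$. Order this basis lexicographically. If a real polynomial $u$ has leading coefficient~1, then $|\Phi u|$ is at least the Mahler measure of $\Phi u$, hence at least $e^{m(\Phi)}$. By Gram--Schmidt, the sublattice has covolume at least $\exp(m(\Phi)\prod_i(K-D_i))$.

The quotient lattice has the inverse covolume, and rank $(D+o(1))K^d$. Minkowski's theorem gives an integral $s$ not divisible by $\Phi$, and a real multiple $\Phi u$, such that
\[
|s-\Phi u|\le\exp\bigl(-Km(\Phi)/D+o(K)\bigr).
\]
Subtracting an integral multiple of $\Phi$ from $s$, we may take the coefficients of $u$ in $[0,1)$. Then $h(s)=O(\log K)$.

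Substitute $z=\psi(x)$ and apply Lemma~\ref{lem:value} with $L=cBMK$, using $s$ at the finite places and $s-\Phi u$ at the infinite ones. The product formula gives
\[
Km(\Phi)/D\le KM\sum_iq(\lambda_i)+L/S+o(K).
\]
Let $K\to\infty$ and use \eqref{eq:ratio}.
\end{proof}

\section{The case of large heights}

\subsection{Reduction to a nondegenerate quotient}

We begin with a version of Ax's theorem \cite{Ax}, proved by his argument with Lie derivatives. What matters is that the quotient is a product and has polynomial size. For abelian varieties, a product statement without bounds is in \cite{OAI}.

\begin{lemma}\label{lem:ax}
Let $X=\prod_jX_j$, with $X_j\subset\Gm^{n_j}$ irreducible over $\CC$ of degree at most $B$. Let $R\subset\R^n$ be a subspace. Suppose that, at a general point $x\in X$, the forms in $R\otimes\CC$ vanishing on $T_xX$ make up a space $K_x$ of dimension $e\ge1$. Then there is a product $\pi=\prod_j\pi_j$ of surjective homomorphisms, with entries bounded by $B^c$, such that
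\[
\dim\bigl((\pi^*)^{-1}R\bigr)-\dim(\pi X)\ge e.
\]
\end{lemma}

\begin{proof}
Let $F=\CC(X)$, and let $\mathcal K$ be the kernel of $R\otimes_\R F\to\Omega_{F/\CC}$. Let $R_0\subset R\otimes\CC$ be the smallest complex subspace with $\mathcal K\subset R_0\otimes F$, and let $(\omega_i)$ be a basis of it. Let $\mathcal D$ be the space of derivations of $F/\CC$ annihilated by all the $\omega_i$.

The $\omega_i$ are closed. Taking the Lie derivative of a relation $\sum f_i\omega_i=0$ along $\partial\in\mathcal D$ thus gives $\sum(\partial f_i)\omega_i=0$. It follows that $\mathcal D$ kills the entries of the reduced echelon basis of $\mathcal K$. So $\mathcal D$ is tangent to the fibers of the rational map $x\mapsto K_x$.

Restrict to a dense open set on which $X$ is smooth and this map is regular of constant rank. Let $Z_x$ be the component through $x$ of the fiber through $x$. This fiber is the set of points where $K_x$ is conormal to $X$. It is cut out by Jacobian minors, so $\deg(\overline{Z_x})\le B^c$.

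Let $E_j(x)\subset\Q^{n_j}$ be spanned by the characters constant on the $j$-th projection of $Z_x$. By Lemma~\ref{lem:trop}(3), it has an integral basis bounded by $B^c$. Hence a single space $E=\bigoplus_jE_j$ equals $\bigoplus_jE_j(x)$ for a dense set of $x$.

Take such an $x$. Since $X$ is a product, the $j$-th block of a form in $K_x$ is conormal to $X_j$ at every point of the $j$-th projection of $Z_x$. In particular it vanishes on that projection. By Lemma~\ref{lem:trop}(3) again, $K_x\subset E\otimes\CC$. By density and minimality, $R_0\subset E\otimes\CC$.

On the other hand, the characters in $E$ are constant on these $Z_x$, so $\mathcal D$ kills them. Their differentials therefore lie in the $F$-span of the $\omega_i$, which has dimension $\dim(R_0)-e$. Let the rows of $\pi_j$ be a bounded basis of $E_j$. Then
\[
\dim(\pi X)\le\dim(R_0)-e\le\dim\bigl(R\cap(E\otimes\R)\bigr)-e.\qedhere
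\]
\end{proof}

A \emph{quotient of size $B'$} is a product $\pi=\prod_j\pi_j$ of surjective homomorphisms with entries bounded by $B'$. Suppose $B'\ge B$. If $Q$ has level $B$, then $\pi Q$ is a scaled point of level $B'^{\,c}$, with the same $H_j$. A $(k,B,\theta)$-support $X$ of $Q$ gives a $(k,B'^{\,c},B'^{\,c}\theta)$-support $\pi X$ of $\pi Q$, by taking closures of images. A cut of size $S\ge B'$ for $\pi X$ pulls back to a cut of size $S^c$ for $X$.

For a set $J$ of blocks, we write $\lambda_J$ for the part of a vector $\lambda$ in these blocks.

\begin{lemma}\label{lem:reduce}
For each $C$ there is $C'$ with the following property. Let $Q$ have level $B$, let $X$ be a $(k,B,\theta)$-support, and let $J$ be a set of blocks. Let $R$ be a $B^{-C'}$-relation space with $e=\dim(R)-\dim(X)\ge1$. Then there are $B'\in[B,B^{C'}]$, a quotient $\pi$ of size $B'$, and a $B'^{\,-C}$-relation space $R'$ for $\pi Q$ with $\dim(R')-\dim(\pi X)\ge e$, such that one of the following holds:
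\begin{enumerate}
\item[(a)] $\pi_j$ is trivial for all $j\in J$;
\item[(b)] with $d'=\dim(\pi X)$, there are orthonormal $\lambda_0,\dots,\lambda_{d'}\in R'$ and $\tau\in\cT(\pi X^\circ)$ such that $|(\iota_\tau(\lambda_0\wedge\dots\wedge\lambda_{d'}))_J|\ge1/B'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use descending induction on $e$, which is at most $n$. On orthonormal $(d+e)$-tuples, let $g$ be the sum of the numbers $|(\iota_\tau\omega)_J|^2$. Here $\omega$ runs over the exterior products of $d+1$ members of the tuple, and $\tau$ over a maximal linearly independent subset of $\cT(X^\circ)$. The coefficients of $g$ are integers bounded by $B^c$.

Put $\rho=B^{-C_1}$, with $C_1$ to be chosen. Apply Lemma~\ref{lem:loj} to an orthonormal basis of $R$. If $g\ge B^{-cC_1}$ there, then (b) holds with $\pi$ the identity and $B'=B^{cC_1}$, provided $C'$ is large in terms of $C$ and $C_1$.

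Otherwise $g$ vanishes on a tuple within distance $\rho$. Its span $R_1$ is a $B^c\rho$-relation space, if $C'\ge C_1$. By Lemma~\ref{lem:trop}(2), the Pl\"ucker vector $t$ of a general tangent space $T_xX^\circ$ lies in the complex span of $\cT(X^\circ)$. So $(\iota_t\omega)_J=0$ for all $\omega\in\bigwedge^{d+1}(R_1\otimes\CC)$. Let $K_x$ be as in Lemma~\ref{lem:ax}, for $R_1$. Its dimension is at least $e$.

If the dimension is $e$, then $R_1\otimes\CC$ maps onto the cotangent space, and the vectors $\iota_t\omega$ span $K_x$. So $K_x$ has no component in the blocks of $J$. Apply Lemma~\ref{lem:ax} to the product of the other blocks and to $\{\lambda\in R_1:\lambda_J=0\}$. This gives (a) with $B'=B^c$, if $C_1$ is large in terms of $C$.

If the dimension exceeds $e$, Lemma~\ref{lem:ax} gives a quotient $\pi$ of size $B^c$ and a $B^c\rho$-relation space for $\pi Q$ of dimension greater than $\dim(\pi X)+e$. For $C_1$ large, the induction hypothesis applies to these data, with $B^c$ and $2C$ in place of $B$ and $C$. We compose the two quotients and square the resulting $B'$.
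\end{proof}

\subsection{A character of smaller height}

A \emph{$C$-drop at $B'$} for a scaled point is a nonzero vector $b\in\Z^{n_j}$, for some $j\ge1$, such that
\[
|b|\le B',\qquad h(Q_j^b)\le B'^{\,-C}H_j.
\]

\begin{proposition}\label{prop:large}
For each $C$ there is $C'$ with the following property. Let $Q$ have level $B$, gap $B^{C'}$ and $n_0=0$. Suppose that it has a $(\Qb,B,B^{-C'})$-support $X$ and a $B^{-C'}$-relation space of dimension greater than $\dim(X)$. Then it has a $C$-drop at some $B'\in[B,B^{C'}]$.
\end{proposition}

\begin{proof}
We use induction on $\dim(X)$. Let $c_2$ be a large constant. Apply Lemma~\ref{lem:reduce} with exponent $C+c_2$ and with $J$ the set of all blocks. Since $R'\ne0$, we are in case (b). So $d'$ of the vectors $\lambda_i$ pair with $\tau$ to a number of absolute value at least $B'^{\,-c}$. Replace them by very close rational vectors.

Put $S=B'^{\,C+c_2}$. If $\pi X$ is $S$-generic, Proposition~\ref{prop:vojta} gives
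\[
h(\pi_jQ_j)\le B'^{\,c}\bigl(B'^{\,-C-c_2}+B^{-C'}\bigr)H_j\le B'^{\,-C}H_j
\]
for large $c_2$ and $C'$. Any row of $\pi$ is then a drop.

Otherwise, the gap being large enough, there is a cut. This cannot happen if $\dim(X)=0$. We obtain a $(\Qb,B_1,B_1B^{-C'})$-support of $Q$ of smaller dimension, where $B_1=B^{C_2}$ and $C_2$ does not depend on $C'$. For large $C'$, the induction hypothesis applies with $B_1$ in place of $B$.
\end{proof}

\section{The general case}

\subsection{The block of bounded height}

The next result is the source of positivity. The use of an isogeny to exploit the sharp exponent in Theorem~\ref{thm:bogomolov} comes from Habegger \cite{Hab09b}.

\begin{proposition}\label{prop:positive}
Let $Q$ have level $B$, and let $X$ be a $(k,B,\theta)$-support with $X_0^\circ$ transverse. Let $L\ge B^c$ be an integer, and let $R$ be a $(1/L)$-relation space of dimension $d+1$. Let $\omega$ be the exterior product of an orthonormal basis of $R$. Suppose that $|(\iota_\tau\omega)_{\{0\}}|\ge1/B$ for some $\tau\in\cT(X^\circ)$. Then there are rational vectors $\lambda_0,\dots,\lambda_d$ with
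\[
|\lambda_i|\le B^c,\qquad q(\lambda_i)\le\frac{B^c}L,\qquad m_{X^\circ}(\lambda_0^\flat,\dots,\lambda_d^\flat)\ge\frac{L^{1/(2n_0)}}{B^cL}\,\Pi.
\]
\end{proposition}

\begin{proof}
\emph{Choice of the vectors.} Write $\tau=\tau_0\wedge\tau'$, where $\tau'$ belongs to the product of the blocks $j\ge1$, and put $T=T_{\tau'}$. Since $\iota_{\tau'}\omega\ne0$, the forms in $R$ that vanish on $T$ make up a space of dimension $d_0+1$. Take an orthonormal basis $\nu_0,\dots,\nu_d$ of $R$ whose first $d_0+1$ members span this space. Denote by a bar the part in block $0$. Then
\[
(\iota_\tau\omega)_{\{0\}}=\pm\langle\nu_{d_0+1}\wedge\dots\wedge\nu_d,\tau'\rangle\;\iota_{\tau_0}(\bar\nu_0\wedge\dots\wedge\bar\nu_{d_0}).
\]
Both factors have norm at most $B^c$, so both have norm at least $B^{-c}$.

In particular, the matrix with rows $\bar\nu_0,\dots,\bar\nu_{d_0}$ has a minor of order $d_0+1$ and absolute value at least $B^{-c}$. Permute the coordinates of block $0$, and change the basis $\nu_0,\dots,\nu_{d_0}$ by a matrix that is bounded, with its inverse, by $B^c$. We may then assume that these rows form a matrix $(I\ \ A)$.

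Choose rational vectors $\nu_i'$ within $c/L$ of the $\nu_i$. For $i\le d_0$ we require that $\nu_i'$ still vanishes on $T$, and that the $\bar\nu_i'$ form a matrix $(I\ \ A'/L)$ with $A'$ integral. Let $\xi_1,\dots,\xi_{n_0}$ be the list consisting of $\nu_0',\dots,\nu_{d_0}'$, followed by the last $n_0-d_0-1$ standard basis vectors of block $0$ divided by $L$. Put $\zeta=(\nu'_{d_0+1},\dots,\nu'_d)$.

All these vectors have norm at most $B^c$ and satisfy $q\le B^c/L$. The $\xi_i$ vanish on $T$, and the $L\bar\xi_i$ are the rows of the isogeny
\[
M=\begin{pmatrix}LI&A'\\0&I\end{pmatrix}.
\]
The vectors $\lambda_i$ will be those of $\zeta$, together with $d_0+1$ of the $\xi_i$.

\emph{Degeneration.} Degenerate the blocks $j\ge1$ and leave block $0$ fixed. We obtain a component $X_0^\circ\times\gamma T$ of an initial degeneration of $X^\circ$, with $\gamma$ algebraic. Clear the denominators of the $\xi_i^\flat$ by a common factor. On this component they then define a translate of a multiple of $M$, applied to the first factor.

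Since $M$ is an isogeny, this translation can be absorbed by replacing $X_0^\circ$ with a translate $Y$, the same for all $i$. The characters $\zeta^\flat$ map each coset of $T$ onto a full torus. So, for a set $I$ of $d_0+1$ indices, the image of the component is the product of that torus with an image of $Y$. By Lemma~\ref{lem:trop}(1),
\begin{equation}\label{eq:face}
m_{X^\circ}(\xi_I^\flat,\zeta^\flat)\ge\deg_T(\zeta^\flat)\,m_Y(M_I/L)\ge B^{-c}\,\Pi\,L^{-d_0-1}m_Y(M_I).
\end{equation}

\emph{The Bogomolov bound.} The variety $Y$ is transverse, of degree at most $B$ and codimension $e=n_0-d_0\ge1$, and $\tau_0\in\cT(Y)$. Some $d_0$ of the vectors $\bar\xi_i$ pair with $\tau_0$ to a number of absolute value at least $B^{-c}$. Hence
\[
B^{-c}L^{d_0}\le\deg(M_*Y)\le B^cL^{d_0}.
\]
The matrix $M'=LM^{-1}$ is integral, of determinant $L^{e-1}$. Let $Y'$ be a component of the preimage of $Y$ under $M'$. It is transverse, and the $L$-th power map sends it onto $M(Y)$. Comparing degrees,
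\[
L^{d_0}\deg(Y')=\deg(M_*M'_*Y')\le L^{e-1}\deg(M_*Y),
\]
so $\deg(Y')\le B^cL^{e-1}$. Theorem~\ref{thm:bogomolov} gives
\[
\mu(M(Y))=L\,\mu(Y')\ge B^{-c}L^{1/e-(e-1)/(2n_0^2)}\ge B^{-c}L^{1/(2n_0)}.
\]
By \eqref{eq:zhang},
\[
\sum_Im_Y(M_I)=\hh(M_*Y)\ge B^{-c}L^{d_0+1/(2n_0)}.
\]
We take the largest term of this sum in \eqref{eq:face}.
\end{proof}

\begin{proposition}\label{prop:bounded}
For each $C$ there is $C'$ with the following property. Let $Q$ have level $B$ and gap $B^{C'}$. Let $X$ be a $(\Q,B,B)$-support, and let $R$ be a $B^{-C'}$-relation space with $\dim(R)>\dim(X)$. Then one of the following holds:
\begin{enumerate}
\item there is $b\in\Z^{n_0}\setminus\{0\}$ such that $|b|$ and the degree of $Q_0^b$ over $\Q$ are at most $B^{C'}$;
\item there are $B'\in[B,B^{C'}]$, a product $Z$ of $\Q$-irreducible varieties with $Q_j\in Z_j\subset X_j$, a quotient $\pi$ of size $B'$ with $\pi_0$ trivial, and a $B'^{\,-C}$-relation space $R'$ for $\pi Q$, such that
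\[
\dim(R')-\dim(\pi Z)\ge\dim(R)-\dim(Z).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $\dim(X)$. Apply Lemma~\ref{lem:reduce} with $J=\{0\}$ and exponent $C+c_2$, where $c_2$ is a large constant. Case (a) gives (2) with $Z=X$. Assume (b), so that $\pi_0$ is not trivial.

If $\pi_0X_0^\circ$ is not transverse, Lemma~\ref{lem:trop}(3) gives a nontrivial character of norm at most $B'^{\,c}$ that is constant on it. The conjugates of this constant are the values on the conjugate components, of which there are at most $B'^{\,c}$. This gives (1), and covers the case $\dim(X)=0$.

If it is transverse, apply Proposition~\ref{prop:positive} to $\pi Q$, with $L=\lfloor B'^{\,c_2}\rfloor$. Were $\pi X$ an $L$-generic support, Proposition~\ref{prop:small} would give $L^{1/(2n)}\le B'^{\,c}$, with $c$ independent of $c_2$. This is false for large $c_2$. The gap is large enough when $C'$ is large, so there is a cut. We obtain a $(\Q,B_1,B_1)$-support of smaller dimension inside $X$, where $B_1=B^{C_2}$ and $C_2$ does not depend on $C'$. The induction hypothesis applies to it and to $R$.
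\end{proof}

\subsection{Choosing the blocks}

We now arrange that the gaps are large and that there is no drop.

\begin{lemma}\label{lem:scales}
Let $\cF$ be a computable function on the positive integers, with positive integer values. There is $C_0$, computable from $N$ and $\cF$, with the following property. For $P\in\Gm^N(\Qb)$ and $\Delta\ge N+2$, there are an integer $C\le C_0$, a number $B\in[\Delta,\Delta^{C_0}]$, and an isogeny with entries bounded by $B$ that maps $P$ to a scaled point with
\begin{enumerate}
\item $r\le N$, level $B$ and gap $B^{\cF(C)}$;
\item no $C$-drop at any $B'\in[B,B^{\cF(C)}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t=(N+1)(N^2+1)$ and $G_{t+1}=1$. For $i=t,\dots,0$, put
\[
A_i=3G_{i+1}+1,\qquad G_i=4\,\cF(A_i)\,G_{i+1}^2.
\]
At stage $i$ we have an isogeny with entries bounded by some $B$, and a scaled structure on the image of $P$, of level $B$ and gap $B^{G_i}$. Each block $j\ge1$ has a marked coordinate, of height at least $H_j/2$.

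We start with the identity. If all coordinates have height at most $\Delta^{G_0}$, we put them in block $0$ and take $B=\Delta^{G_0}$. Otherwise we put them in block $1$, take $B=\Delta$, and let $H_1$ be their largest height rounded up.

If (2) holds at stage $i$ with $C=A_i$, we stop. Otherwise let $b$ be an $A_i$-drop at $B'$, in block $j$. It is not supported on the marked coordinate alone. Replace an unmarked coordinate occurring in $b$ by the monomial with exponent $b$. The new isogeny has entries bounded by $B'^{\,3}$.

Let $H'$ be the least positive integer bounding the height of the new coordinate, and put $T=B'^{\,3G_{i+1}}$. The old gap is at least $T^{G_{i+1}}$ and at least $TB'$. So
\[
H'\le1+H_j/(TB')<H_j/T.
\]
Let $l$ be the least index with $H'\le TH_l$. If $H'\ge H_l/T$, then $l<j$. We move the new coordinate to block $l$ and replace $B$ by $T$. If $H'<H_l/T$, then $l\ge1$. We make it the marked coordinate of a new block of scale $H'$, between the blocks $l-1$ and $l$, and replace $B$ by $B'^{\,3}$. In both cases we have reached stage $i+1$.

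At most $N$ blocks are created. Between two creations, each step moves a coordinate to a lower block, which can happen at most $N^2$ times. So the process stops before stage $t$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
For each $N$ there is an effectively computable $c$ with the following property. Let $W\subset\Gm^N$ be $\Q$-irreducible of size $(\Delta,\Delta)$ with $\Delta\ge2$, and let $P\in W(\Qb)$. Suppose that $h(P^\lambda)\le\Delta^{-c}|\lambda|$ for all $\lambda$ in a subspace of $\R^N$ of dimension $\dim(W)+1$. Then there is $b\in\Z^N\setminus\{0\}$ such that $b$ and $\gamma=P^b$ satisfy \eqref{eq:bounds}.
\end{theorem}

\begin{proof}
We use induction on $w=\dim(W)$, and we may assume $\Delta\ge N+2$. Let $c_2$ be a large integer depending only on $N$. Given $C$, let $C_1$ be the exponent that Proposition~\ref{prop:large} attaches to $2C$. Let $C_2$ be the exponent that Proposition~\ref{prop:bounded} attaches to $c_2C_1$. Both are taken for tori of dimension at most $N(N+1)$. Apply Lemma~\ref{lem:scales} with $\cF(C)=c_2^2C_1C_2$.

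Replace $P$ and $W$ by their images under the isogeny. Now $P=(P_0,\dots,P_r)$ is a scaled point with blocks of dimensions $N_j$, and $W$ has size $(B^c,B^c)$. Since $|\lambda^\flat|\le|\lambda|$, the point $P$ has a $B^{-\cF(C)}$-relation space $\mathcal R$ of dimension $w+1$, provided the exponent in the statement is large enough. We shall derive a forbidden drop unless the conclusion holds.

\emph{Step 1: adding the lower blocks.} Put $Q_j=(P_0,\dots,P_j)$, and let $X_j$ be the closure of the corresponding projection of $W$. With the same $H_j$, this is a scaled point $Q$ with a $(\Q,B^c,B^c)$-support $X$. The character space of its $j$-th block is $\cV_j\oplus\R^{N_j}$, where $\cV_j$ belongs to the copy of $(P_0,\dots,P_{j-1})$.

Put $\cV=\bigoplus_j\cV_j$ and $R=\cV\oplus\mathcal R$, an orthogonal sum. Because of the gap, $\cV$ and $R$ are $B^{c-\cF(C)}$-relation spaces for $Q$. Since $\dim(X_{j-1})\le\dim(\cV_j)$ and $X_r=W$, we have $\dim(R)>\dim(X)$.

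Apply Proposition~\ref{prop:bounded}. Its first alternative proves the theorem, because the coordinates of $P_0$ have height at most $B$. Assume the second. It provides $B_1\in[B,B^{cC_2}]$, a product $Z$, a quotient $\pi$ of size $B_1$, and a $B_1^{-c_2C_1}$-relation space $R'$.

\emph{Step 2: removing the copies.} Let $E=\bigoplus_jE_j$ be the real row space of $\pi$. Write
\[
E^+=E+\cV=\cV\oplus\bigoplus_jE_j',\qquad E_j'\subset\R^{N_j},\quad E_0'=0.
\]
Let $z$ and $z^+$ be the dimensions of the images of $Z$ under the quotients defined by $E$ and $E^+$. Then
\[
z^+-z\le\dim(E^+)-\dim(E)=\dim(\cV)-\dim(E\cap\cV).
\]
On $E\cap(E\cap\cV)^\perp$, the projection along $\cV$ is injective. By Cramer's rule, it shrinks norms by a factor at most $B_1^c$. Let $R''\subset\bigoplus_jE_j'$ be the projection of $\pi^*R'\cap(E\cap\cV)^\perp$. It is a $B_1^{c-c_2C_1}$-relation space for $P$, and
\begin{equation}\label{eq:count}
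\dim(R'')\ge\dim(R)-\dim(Z)+z-\dim(E\cap\cV)\ge w+1-(\dim(Z)-z^+).
\end{equation}

\emph{Step 3: comparing dimensions.} For each $j$, choose an integral basis of $E_j'$ bounded by $B_1^c$, and complete it to a basis of $\R^{N_j}$ by standard vectors. List the resulting characters $\chi_1,\dots,\chi_N$ block by block, with those of $E_j'$ first in block $j$. Call $\chi_i$ \emph{free} if, on $W$, it is transcendental over the previous ones. Let $a_j$ be the number of free characters in $E_j'$, and $a_j'$ the number of other free characters in block $j$. Then $\sum_j(a_j+a_j')=w$.

Each $\chi_i$ that is not free satisfies on $W$ an irreducible equation $f_i=0$ over $\Q$, involving only $\chi_i$ and earlier free characters. It has size $(B_1^c,B_1^c)$. Its leading coefficient with respect to $\chi_i$ does not vanish on $W$. If one of these coefficients vanishes at $P$, then the original point lies on a $\Q$-irreducible variety of smaller dimension and size $(\Delta^c,\Delta^c)$. We then conclude by induction. So assume that none vanishes at $P$.

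The equations belonging to the blocks up to $j$ hold on $Z_j$. Their leading coefficients do not vanish identically there, because $Q_j\in Z_j$. So the function field of $Z_j$ has transcendence degree at most $a_j'$ over the field generated by the characters in $\cV_j\oplus E_j'$. Hence $\dim(Z)-z^+\le\sum_ja_j'$, and \eqref{eq:count} gives
\[
\dim(R'')>\sum_ja_j.
\]

\emph{Step 4: the drop.} Let $P_j'$ be the tuple of values at $P$ of the chosen basis of $E_j'$. In the equations $f_i$ attached to this basis, replace the characters of the lower blocks by their values at $P$. The leading coefficients are still nonzero at $P_j'$. So $P_j'$ lies on an irreducible variety over $\Qb$ of dimension at most $a_j$ and size $(B_1^c,B_1^cH_{j-1})$.

Put $B_2=B_1^c$, with $c$ large but independent of $c_2$. The scaled point $P'$ has empty block $0$ and level $B_2$. If $c_2$ is large, it has gap $B_2^{C_1}$ and a $(\Qb,B_2,B_2^{-C_1})$-support of dimension at most $\sum_ja_j$. Moreover $R''$ gives a $B_2^{-C_1}$-relation space for it, of larger dimension.

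By Proposition~\ref{prop:large}, $P'$ has a $2C$-drop at some $B'\in[B_2,B_2^{C_1}]$. In the coordinates of $P$, this is a $C$-drop at $B'^{\,2}\le B^{\cF(C)}$. This contradicts Lemma~\ref{lem:scales}.
\end{proof}

To pass from points to subvarieties we use a simple remark.

\begin{lemma}\label{lem:dense}
On an irreducible subvariety $Y$, the points of rank at most $\dft(Y)$ are dense. If $Y$ is defined over $\Qb$, the algebraic ones are already dense.
\end{lemma}

\begin{proof}
Choose $\dim(Y)$ coordinates that are algebraically independent on $Y$. The points where they are all roots of unity are dense. These conditions are independent of the relations defining $\langle Y\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
An atypical subvariety $Y$, possibly complex, lies in a component of $W\cap\langle Y\rangle$. This component is atypical and defined over $\Qb$, so we may assume that it is $Y$. By Lemma~\ref{lem:dense}, $Y$ has a dense set of algebraic points with more than $\dim(W)$ independent multiplicative relations. Apply Theorem~\ref{thm:main} to each of them and to the union of the conjugates of $W$, which has size $(\Delta^2,\Delta^2)$. By Northcott's theorem, only finitely many pairs $(b,\gamma)$ arise. As $Y$ is irreducible, one of the equations $x^b=\gamma$ holds on all of $Y$.
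\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:surfaces}]
Intersect $W$ with all the hypersurfaces $x^b=\gamma$ allowed by \eqref{eq:bounds}. Since $W$ is transverse, we obtain a computable finite set of irreducible curves. Every atypical subvariety of $W$ lies in one of these curves, and is atypical in it.

For each curve, compute the constant characters and the multiplicative relations among their values. If there is such a relation, it gives a torsion coset of codimension~1 containing the curve. Otherwise the effective form of Maurin's theorem \cite{BHMZ,Hab12} lists the finitely many atypical points of the curve. For each point we compute a torsion coset of codimension~1 containing it.
\end{proof}

\section{Uniform bounds and sparse systems}

In this section all varieties are complex. Fibered powers were used by Stoll to derive uniformity from the Zilber--Pink conjecture \cite{Sto}. The argument turns out to need only the cosets given by Theorem~\ref{thm:A}, and so it becomes effective.

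\begin{proposition}\label{prop:uniform}
There is a computable function $C=C(N,\delta,\ell)$ with the following property. Let $W\subset\Gm^N$ be irreducible of degree at most $\delta$, and let $\Gamma\subset\CC^\times$ be a subgroup of rank at most $\ell$. Let $\Sigma$ be the set of $P\in W$ for which the lattice $\{b:P^b\in\Gamma\}$ has rank greater than $\dim(W)$. Then $\Sigma$ is covered by at most $C$ hypersurfaces $x^b=\gamma$, with $0<|b|\le C$ and $\gamma\in\CC^\times$.
\end{proposition}

\begin{proof}
Put $w=\dim(W)$. The variety $W$ is the zero set $V(a)$ of a family of polynomials whose number and degrees are effectively bounded. Here $a\in\CC^s$ is the vector of their coefficients. Put $m=s+\ell+1$.

Let $\mathcal W\subset\Gm^{Nm}$ be the closure of the union of the sets $V(a)^m$, over all $a\in\CC^s$ with $\dim V(a)\le w$. It has dimension at most $s+mw$. It is defined over $\Q$, and equations for it can be computed by elimination from $N$, $\delta$, $\ell$ and $w$. By Theorem~\ref{thm:A}, applied to its components, we can compute a finite set $\Xi$ of pairs $(b,\gamma)$ such that each atypical point of each component satisfies one of the equations $x^b=\gamma$.

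A point of $\Sigma^m$ lies in $\mathcal W$ and has at least $m(w+1)-\ell>s+mw$ independent multiplicative relations. So it satisfies one of these equations.

Suppose that $\Sigma$ is not covered by $\#\Xi$ hypersurfaces $x^{b_i}=\gamma'$, where $b_i$ is a nonzero block of an exponent $b=(b_1,\dots,b_m)$ from $\Xi$. Then we can choose $P_1,\dots,P_m\in\Sigma$ in turn so that
\[
P_i^{b_i}\ne\gamma\prod_{l<i}P_l^{-b_l}
\]
for every $(b,\gamma)\in\Xi$ whose last nonzero block is $b_i$. The point $(P_1,\dots,P_m)$ satisfies none of the equations, a contradiction.
\end{proof}

\begin{lemma}\label{lem:defect}
Let $W\subset\Gm^N$ be irreducible of degree at most $\delta$. There is a polynomial, of degree effectively bounded in terms of $N$ and $\delta$, that does not vanish on $W$ but vanishes on every irreducible $Y\subset W$ with $\dft(Y)<\dft(W)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:trop}(3), an isogeny with effectively bounded entries maps $W$ onto $\{a\}\times W'$, with $W'\subset\Gm^{N'}$ transverse. Isogenies preserve rank and dimension. Let $\Gamma$ be generated by the coordinates of $a$. Then
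\[
\dft(W)=\rank(\Gamma)+N'-\dim(W').
\]
If a point $(a,P')$ has rank smaller than this, then $P'$ lies in the set $\Sigma$ of Proposition~\ref{prop:uniform} for $W'$ and $\Gamma$. Take the product of the binomials given there, and pull it back. It does not vanish on $W$, as $W'$ is transverse. It vanishes on each $Y$, by Lemma~\ref{lem:dense}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Fix an integer $e$. We claim that the maximal irreducible subvarieties of $W$ of defect at most $e$ are effectively bounded in number and degree, independently of $e$. If $\dft(W)\le e$, the only one is $W$. Otherwise they all lie in the hypersurface section given by Lemma~\ref{lem:defect}. The components of this section are effectively bounded in number and degree, and we conclude by induction on the dimension.

Now take $e=\codim(W)-1$. Each atypical subvariety has rank less than $N$, so it lies in a torsion coset of codimension~1.
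\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Here ``bounded'' means effectively bounded in terms of $N$. Let $Y\subset\Gm^N$ be irreducible of bounded degree. Let $T$ be the smallest torsion coset containing it, and $T'\subset T$ the smallest coset containing it. By Lemma~\ref{lem:trop}(3), $T'$ has bounded degree. It is cut out in $T$ by $\dim(T)-\dim(T')$ binomials.

Add to these binomials $\dim(T')-\dim(Y)$ general linear combinations of equations of $Y$ of bounded degree. We get $e=\dft(Y)$ Laurent polynomials $F_i$. Their zero set in $T$ has $Y$ as a component, and its components are bounded in number and degree.

Choose $G$ of bounded degree that vanishes on the other components but not on $Y$, and is divisible by the polynomial of Lemma~\ref{lem:defect} for $Y$. Then
\[
Y\setminus V(G)=\bigl(T\cap V(F_1,\dots,F_e)\bigr)\setminus V(G).
\]
Start with the linear variety defined by $(\alpha_{i,j})$, and repeat with the components of $Y\cap V(G)$. This gives a bounded list of tuples whose sets cover the linear variety. Their preimages under $\varphi$ cover the solution set.

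Let $Z$ be the closure of a component of one of these preimages. By the choice of $G$, we have $\dft(\overline{\varphi(Z)})\ge e$. The fibers of $Z\to\varphi(Z)$ lie in those of $\langle Z\rangle\to\varphi(\langle Z\rangle)$, so $\dft(Z)\ge e$ as well. Since $\varphi^{-1}(T)$ is a union of torsion cosets of equal dimension,
\[
\dim(\varphi^{-1}(T))-\dim(Z)\ge\dft(Z)\ge e.
\]
The reverse inequality holds because there are $e$ equations.
\end{proof}

\section{Examples}

The first example is a case where the result is completely effective. The second shows what remains out of reach.

\begin{example}
Let $C_1,C_2\subset\Gm^3$ be transverse curves over $\Qb$. Bays and Habegger studied the points $x\in C_1$ such that $x^n\in C_2$ for some $n\ge1$ \cite{BH}. The surface $W=C_1\times C_2\subset\Gm^6$ is transverse. It is covered by the anomalous curves $\{x\}\times C_2$, so the bounded height theorem gives nothing for it.

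The points $(x,x^n)$ have rank at most $3$, while $\codim(W)=4$, so they are atypical. By Corollary~\ref{cor:surfaces}, we can compute finitely many nonzero pairs $(b,b')\in\Z^3\times\Z^3$ such that every solution $(x,n)$ satisfies $x^{b+nb'}=1$ for one of them.
\end{example}

\begin{example}\label{ex:unit}
Let $\gamma_1,\dots,\gamma_\ell$ be multiplicatively independent algebraic numbers, and let
\[
W=\{(\gamma_1,\dots,\gamma_\ell)\}\times V(y_1+y_2+y_3-1)\subset\Gm^{\ell+3}.
\]
The atypical points of this surface are the solutions of $y_1+y_2+y_3=1$ in the division group of $\langle\gamma_1,\dots,\gamma_\ell\rangle$. Theorem~\ref{thm:A} is satisfied trivially, by the equation $x_1=\gamma_1$. Theorem~\ref{thm:B} bounds, in terms of $\ell$ alone, the number of torsion cosets needed to contain the solutions.

Computing these torsion cosets would reduce the unit equation in three unknowns to finitely many curves, where linear forms in logarithms apply. So the transversality in Corollary~\ref{cor:surfaces} cannot be dropped without solving that equation effectively.
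\end{example}

\end{document}
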